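\documentclass{amsart}
\usepackage{amssymb}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}

\newcommand{\abs}[1]{\left\lvert#1\right\rvert}
\newcommand{\norm}[1]{\left\lVert#1\right\rVert}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\GG}{\mathcal{G}}
\DeclareMathOperator{\rank}{rank}

\begin{document}

\title{Boyd's conjecture for nonreciprocal polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M(P)$ denote Mahler's measure of a polynomial $P$ with integer coefficients in any number of variables.
Boyd conjectured that these numbers form a closed set.
We prove that the set of measures of irreducible nonreciprocal polynomials is closed, and that the measure of such a polynomial tends to infinity with the dimension of its Newton polytope.
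In fact, those with $M(P)\leq B$ arise from finitely many polynomials by monomial substitution and removal of cyclotomic factors.
In one variable, the number of them of degree at most $d$ grows only polynomially in $d$.
The proofs rest on a converse to the inequalities of Landau and Gon\c{c}alves: every irreducible nonreciprocal $P$, whatever its degree, divides a nonzero integer polynomial $V$ with
\[
\log\norm{V}_2 \ll M(P)^9.
\]
\end{abstract}

\maketitle

\section{Introduction}\label{secIntro}

Let $R_s=\Z[x_1^{\pm1},\ldots,x_s^{\pm1}]$ denote the ring of Laurent polynomials in $s$ variables with integer coefficients.
This ring has unique factorization, and its units are the monomials $\pm x^\gamma$ with $\gamma\in\Z^s$.
For a nonzero Laurent polynomial $F$, put
\[
\norm{F}_2=\left(\int_{\T^s}\abs{F}^2\right)^{1/2}
\qquad\text{and}\qquad
M(F)=\exp\left(\int_{\T^s}\log\abs{F}\right),
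\]
where the torus $\T^s$, given by $\abs{x_1}=\cdots=\abs{x_s}=1$, carries its Haar probability measure.
The number $M(F)$ is \textit{Mahler's measure} of $F$.
It is multiplicative, and it is at least~$1$ when $F\in R_s$.
Landau's inequality $M(F)\leq\norm{F}_2$ therefore gives
\begin{equation}\label{eqnLandau}
M(P)\leq\norm{V}_2
\end{equation}
whenever $P$ divides a nonzero element $V$ of $R_s$.
If $V\in R_1$ has at least two terms, Gon\c{c}alves' inequality \cite{Goncalves} improves this to $M(P)^2+M(P)^{-2}\leq\norm{V}_2^2$, and Borwein, Mossinghoff, and Vaaler \cite{BMV} found analogues of that inequality for the other $L_p$ norms.
So the divisors of short integer polynomials have small measure.
It is natural to ask whether all irreducible polynomials of small measure arise in this way.

This question is closely tied to the main open problems about the values of $M$.
Lehmer \cite{Lehmer} asked whether $1$ is isolated among the measures of integer polynomials.
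In 1981 Boyd \cite{Boyd} made the stronger conjecture that the measures of integer polynomials in any number of variables form a closed subset of $\R$.
Writing $\dim F$ for the dimension of the Newton polytope of $F$, that is, of the convex hull of its exponents, he also asked whether $M(P)\to\infty$ as $\dim P\to\infty$ with $P$ irreducible \cite[p.~461]{Boyd}.
Smyth \cite{SmythClosed} proved that the measures of the integer polynomials of bounded length form a closed set, and Dobrowolski and Smyth \cite{DS} did the same for a bounded number of terms.
Smyth conjectured that every bounded set of measures is already attained by polynomials of bounded length, and observed that Boyd's conjecture would follow.

Let $F^*(x)=F(x_1^{-1},\ldots,x_s^{-1})$, and call $F$ \textit{reciprocal} if $F^*/F$ is a unit.
Smyth \cite{Smyth71} answered Lehmer's question for nonreciprocal $F\in R_1$ by proving that
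\begin{equation}\label{eqnSmyth}
M(F)\geq\theta_0=M(z^3-z-1)=1.3247\ldots.
\end{equation}
Little has been known about the rest of the spectrum of measures of nonreciprocal algebraic numbers; see \cite[Section~5.1]{SmythSurvey}.
It contains the Pisot numbers, which form a closed set by a theorem of Salem \cite{Salem}, and it omits an interval of length $0.00026$ just above $\theta_0$ \cite{DD}.
To our knowledge, it had not been ruled out that the spectrum is dense in a half-line.

We settle Boyd's conjecture, and his question on the dimension, in the nonreciprocal case.
Let $\NN$ be the set of all irreducible nonreciprocal elements of the rings $R_1,R_2,\ldots$, and for $r\geq1$ let
\[
\MM_r=\{M(P): P\in\NN,\ \dim P\geq r\}.
\]
Constants are reciprocal, so $\MM_1$ consists of the measures of all members of $\NN$.

\begin{thm}\label{thmClosed}
For each $r\geq1$ the set $\MM_r$ is closed, and all of its limit points lie in $\MM_{r+1}$.
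Its least element $\beta_r$ satisfies
\begin{equation}\label{eqnBeta}
c\left(\frac{r}{\log 2r}\right)^{1/4}\leq\beta_r\leq(r+1)^{1/2},
\end{equation}
where $c$ is a positive absolute constant.
\end{thm}

Being closed and countable, $\MM_1$ is nowhere dense.
Every interval therefore has a subinterval containing no measure of a nonreciprocal algebraic number.
Moreover, the $r$th derived set of $\MM_1$ lies in $[\beta_{r+1},\infty)$, so a bounded interval meets only finitely many of the derived sets.

Behind Theorem~\ref{thmClosed} is a description of the polynomials themselves.
If $G=\sum c_\gamma x^\gamma$ lies in $R_t$ and $A:\Z^t\to\Z^s$ is a homomorphism, we write $G_A=\sum c_\gamma x^{A\gamma}$.
This is the element of $R_s$ obtained by substituting a monomial for each variable of $G$.

\begin{thm}\label{thmFamilies}
For each real number $B$ there is a finite set $\GG\subset\NN$, whose members have measure at most $B$, with the following property.
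If $P\in\NN\cap R_s$ and $M(P)\leq B$, then
\[
G_A=\Phi P
\]
for some $G\in\GG$, some homomorphism $A$, and some $\Phi\in R_s$ with $M(\Phi)=1$.
\end{thm}

The set $\GG$ does not depend on $s$.
When $s=1$, Kronecker's theorem shows that $\Phi$ is a unit times a product of cyclotomic polynomials.
Since $M(P)=M(G_A)$, the theorem includes the nonreciprocal case of Smyth's conjecture.

We can also count these polynomials.
The degree of an element of $R_1$ will mean the difference between its largest and smallest exponents.
Let $N(B,d)$ be the number of $P\in\NN\cap R_1$, taken up to units, with $\deg P\leq d$ and $M(P)\leq B$.
For fixed $B\geq\theta_0$, a theorem of Dubickas and Konyagin \cite{DK} gives $N(B,d)\leq B^{(1+o(1))d}$.
The true growth is polynomial.

\begin{thm}\label{thmCount}
Let $r\geq1$.
If $B<\beta_{r+1}$, then $N(B,d)\ll_B d^r$.
If $B>\beta_r$, then $N(B,d)\gg_B d^r$ for all large $d$.
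\end{thm}

This gives the order of magnitude of $N(B,d)$ for every $B>\theta_0$ outside a discrete set.
In particular, there are only polynomially many Pisot numbers of degree at most $d$ in a given bounded interval.
The same holds for the monic integer polynomials with constant term $\pm2$ and all roots outside the closed unit disc, since these lie in $\NN$ and have measure~$2$.
The problem of counting them is posed in \cite{PZ}.

All three theorems are deduced from a converse to \eqref{eqnLandau}, which is most naturally stated for a pair of polynomials.
For nonzero $P$ and $Q$ in $R_s$, define
\[
M(P,Q)=\exp\left(\frac12\int_{\T^s}\log\left(\abs{P}^2+\abs{Q}^2\right)\right).
\]

\begin{thm}\label{thmShort}
Let $B\geq2$ be an integer, and put
\begin{equation}\label{eqnn}
n=\left\lceil 70000\,B^4\log B\right\rceil.
\end{equation}
If $P$ and $Q$ are nonzero elements of $R_s$ with $M(P,Q)<B$, then
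\[
UP+VQ=0
\]
for some nonzero $U$ and $V$ in $R_s$, each of which has at most $n^{2n^2}$ terms, coefficients at most $22B$ in absolute value, and dimension less than $n$.
\end{thm}

None of these bounds involves $s$ or the degrees of $P$ and $Q$.
If $P\in\NN$ we may take $Q=P^*$, for which $M(P,P^*)=\sqrt2\,M(P)$.
As $P$ does not divide $P^*$, it divides $V$, and so
\begin{equation}\label{eqnConverse}
\log M(P)\leq\log\norm{V}_2\ll M(P)^8\bigl(\log 2M(P)\bigr)^3.
\end{equation}
It is necessary here to pass to a multiple.
For example, if $m\equiv2\pmod3$ then $(z^m+z+1)/(z^2+z+1)$ has bounded measure and about $2m/3$ terms.
An example at the end of the paper shows that the right side of \eqref{eqnConverse} cannot be replaced by $o(M(P))$.

It may be helpful to compare Theorem~\ref{thmShort} with two earlier lines of work.
Mignotte \cite{Mignotte} and Bombieri and Vaaler \cite{BV}, among others, used the box principle or Siegel's lemma to find multiples of small height of a polynomial of small measure.
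Their bounds for the number of terms grow with the degree.
On the other hand, Salem \cite{Salem} and Smyth \cite{Smyth71} exploited the representation of $P/P^*$ as a quotient of two analytic functions of controlled size, and Cantor \cite{Cantor} proved that a quotient of bounded analytic functions with integer Taylor coefficients is rational.
Theorem~\ref{thmShort} may be viewed as a uniform companion to Cantor's theorem.
Our proof applies the box principle to the two analytic functions, using a set of exponents of bounded size that is adapted to them.
The method needs a second polynomial $Q$, and we do not know how to find one for an arbitrary reciprocal $P$.
Lehmer's problem and the full conjecture of Boyd are therefore not resolved here.

Section~\ref{secSmall} contains the analytic and combinatorial lemmas needed for Theorem~\ref{thmShort}, and section~\ref{secSubst} collects facts about monomial substitutions.
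The theorems are proved in section~\ref{secProofs}.

\section{Small linear combinations}\label{secSmall}

We order $\Z^s$ lexicographically.
The first lemma is a form of Szeg\H{o}'s theorem, which was extended to several variables by Helson and Lowdenslager \cite{HL}.
We include the short proof of the part we need.

\begin{lemma}\label{lemSzego}
Let $P$ and $Q$ be nonzero elements of $R_s$ with $M(P,Q)<B$.
Then there is a Laurent polynomial $W=1+\sum_{\gamma>0}w_\gamma x^\gamma$ with real coefficients such that
\[
\norm{PW}_2^2+\norm{QW}_2^2\leq B^2.
\]
\end{lemma}

\begin{proof}
Let $w=\abs{P}^2+\abs{Q}^2$ on $\T^s$.
By monotone convergence, $\int\log(w+\epsilon)<2\log B$ for some $\epsilon>0$.
Since $\log(w+\epsilon)$ is continuous, it is bounded above by a real-valued trigonometric polynomial $p$ whose mean $p_0$ is less than $2\log B$.
Write $p=p_0+p_++\overline{p_+}$, where $p_+$ has only positive exponents.
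Then
\[
w\abs{e^{-p_+}}^2=we^{p_0-p}\leq e^{p_0}<B^2
\]
on $\T^s$.
Hence $w\abs{W}^2\leq B^2$ when $W$ is a sufficiently long partial sum of the series $\sum_j(-p_+)^j/j!$.
This $W$ has all the required properties, except that its coefficients may not be real.
Replacing them by their real parts does the same to the coefficients of $PW$ and $QW$, and by Parseval's identity increases neither norm.
\end{proof}

Next we construct the set of exponents.
The argument is an increment argument of a kind familiar in additive combinatorics; compare \cite{GS}.
If $\mu$ is a function on $\Z^s$, then $\mu(E)$ denotes the sum of its values on the set $E$.

\begin{lemma}\label{lemSet}
Let $n\geq10$ be an integer, and let $\mu$ be a nonnegative function on $\Z^s$ with $\mu(\Z^s)\leq1$.
Then there are finite nonempty sets $S$ and $D$ in $\Z^s$ such that $S$ lies in a subgroup of rank less than $n$,
\[
\abs{S}\leq n^{2n^2},\qquad \abs{S+D}\leq\left(1+\frac1n\right)\abs{S},
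\]
and
\begin{equation}\label{eqnStop}
\mu(\gamma-S)\leq\frac1n\qquad\text{for every }\gamma\notin S+D.
\end{equation}
\end{lemma}

\begin{proof}
By a progression with $j$ generators we mean a set
\[
D=\{m_1\gamma_1+\cdots+m_j\gamma_j : m_i\in\Z,\ \abs{m_i}\leq L_i\},
\]
where the $L_i$ are positive integers.
The sums need not be distinct.
The $k$-fold sumset $kD$ is the progression in which each $L_i$ is replaced by $kL_i$.
It is covered by $k^j$ translates of $D$, so
\begin{equation}\label{eqnGrowth}
\abs{kD}\leq k^j\abs{D}.
\end{equation}
If $j<n$, it follows that
\begin{equation}\label{eqnFolner}
\abs{(k+1)D}\leq\left(1+\frac1n\right)\abs{kD}
\end{equation}
for some $k$ with $1\leq k\leq n^3$.
For otherwise
\[
\frac{\abs{(n^3+1)D}}{\abs{D}}>\left(1+\frac1n\right)^{n^3}\geq2^{n^2}>(n^3+1)^n,
\]
contrary to \eqref{eqnGrowth}.

Start with $D_0=\{0\}$.
Given a progression $D_j$ with $j<n$ generators, choose $k$ as in \eqref{eqnFolner} and put $S_j=kD_j$.
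If \eqref{eqnStop} holds for $S_j$ and $D_j$, we stop.
If not, choose $\gamma\notin S_j+D_j$ with $\mu(\gamma-S_j)>1/n$, and put
\[
D_{j+1}=S_j+\{-\gamma,0,\gamma\}.
\]
This is a progression with $j+1$ generators.
It contains $D_j$, and it contains $\gamma-S_j$ because $S_j=-S_j$.
These two sets are disjoint by the choice of $\gamma$, so $\mu(D_{j+1})>\mu(D_j)+1/n$.
By induction $\mu(D_{j+1})>(j+1)/n$, which forces $j+1<n$.

The construction therefore stops at some $j<n$, and we take $S=S_j$ and $D=D_j$.
At each stage $\abs{S_i}\leq n^{3i}\abs{D_i}$ and $\abs{D_{i+1}}\leq3\abs{S_i}$.
Thus
\[
\abs{S}\leq3^jn^{3j(j+1)/2}\leq3^nn^{3n^2/2}\leq n^{2n^2}.
\qedhere
\]
\end{proof}

We shall apply the box principle in the language of entropy.
If a random variable $Y$ takes finitely many values, with probabilities $p_y$, its entropy is $h(Y)=-\sum p_y\log p_y$.
The entropy of a random vector is at most the sum of the entropies of its coordinates.
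Also, $h(Y)\leq-\sum p_y\log q_y$ for any probability distribution $(q_y)$.
When $Y$ is integer-valued, the choice $q_y=\lambda^{\abs{y}}(1-\lambda)/(1+\lambda)$ gives
\begin{equation}\label{eqnGibbs}
h(Y)\leq\log\frac{1+\lambda}{1-\lambda}+\E\abs{Y}\log\frac1\lambda
\qquad(0<\lambda<1).
\end{equation}

\begin{lemma}\label{lemEntropy}
Let $H$ be a positive integer, and let $\xi_1,\ldots,\xi_m$ be independent and uniformly distributed on the integers in $[-H,H]$.
For real numbers $a_1,\ldots,a_m$, put
\[
X=\sum_{i=1}^m a_i\xi_i,\qquad
Y=\left\lfloor X+\tfrac12\right\rfloor,\qquad
\sigma=H\Bigl(\sum_{i=1}^m a_i^2\Bigr)^{1/2}.
\]
Then
\begin{equation}\label{eqnEntLarge}
h(Y)\leq1+\log(2\sigma+2),
\end{equation}
and if $0<\sigma\leq1/4$, then
\begin{equation}\label{eqnEntSmall}
h(Y)\leq4\exp\left(-\frac1{16\sigma^2}\right).
\end{equation}
\end{lemma}

\begin{proof}
Since $\E X^2\leq\sigma^2$, we have $\E\abs{Y}\leq b$, where $b=\sigma+1/2$.
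Taking $\lambda=b/(b+1)$ in \eqref{eqnGibbs} gives $h(Y)\leq\log(2b+1)+1$, which is \eqref{eqnEntLarge}.

For \eqref{eqnEntSmall}, take $\lambda=\exp(-1/(16\sigma^2))$, so that $\lambda\leq1/e$.
Hoeffding's inequality \cite{Hoeffding} states that $\Pr(\abs{X}\geq u)\leq2\exp(-u^2/(2\sigma^2))$ for $u>0$.
Consequently
\[
\E\abs{Y}\leq\sum_{j\geq1}\Pr\left(\abs{X}\geq j-\tfrac12\right)
\leq2\sum_{j\geq1}\lambda^{2(2j-1)^2}\leq\frac{2\lambda^2}{1-\lambda^2}\leq3\lambda^2,
\]
and \eqref{eqnGibbs} yields
\[
h(Y)\leq\frac{2\lambda}{1-\lambda^2}+3\lambda^2\log\frac1\lambda
\leq\left(\frac{2}{1-e^{-2}}+\frac3e\right)\lambda\leq4\lambda.
\qedhere
\]
\end{proof}

We now combine the last two lemmas.
The idea is that a pair of polynomials $U$ and $V$ supported on $S$ has $2\abs{S}$ coefficients, while only about $\abs{S}$ coefficients of $Uf+Vg$ are likely to be of appreciable size.

\begin{lemma}\label{lemBox}
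Let $B\geq2$ be an integer and let $n$ be given by \eqref{eqnn}.
Suppose that $f$ and $g$ are Laurent polynomials in $s$ variables with real coefficients, and that $\norm{f}_2^2+\norm{g}_2^2\leq B^2$.
Then there exist $U$ and $V$ in $R_s$, not both zero, such that every coefficient of $Uf+Vg$ is less than~$1$ in absolute value.
The coefficients of $U$ and $V$ are at most $22B$ in absolute value, and their exponents belong to a set of at most $n^{2n^2}$ points in a subgroup of rank less than $n$.
\end{lemma}

\begin{proof}
Let $f_\gamma$ and $g_\gamma$ be the coefficients of $f$ and $g$, and let $S$ and $D$ be the sets furnished by Lemma~\ref{lemSet} for $\mu(\gamma)=(f_\gamma^2+g_\gamma^2)/B^2$.
Put
\[
H=11B,\qquad q=2H+1,\qquad \ell=4\log(8HB).
\]
Since $8HB=88B^2\leq B^9$, we have
\begin{equation}\label{eqnnLarge}
16H^2B^2\ell\leq69696\,B^4\log B\leq n.
\end{equation}

Let $u$ and $v$ be random polynomials supported on $S$, whose $2\abs{S}$ coefficients are independent and uniformly distributed on the integers in $[-H,H]$.
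Let $X_\gamma$ be the coefficient of $x^\gamma$ in $uf+vg$, and put $Y_\gamma=\lfloor X_\gamma+1/2\rfloor$.
All but finitely many of the $Y_\gamma$ vanish identically.
Lemma~\ref{lemEntropy} applies to $Y_\gamma$, with
\[
\sigma_\gamma^2=H^2B^2\mu(\gamma-S).
\]

For every $\gamma$ we have $2\sigma_\gamma+2\leq2HB+2\leq qB$.
Using \eqref{eqnEntLarge} and the inequality $1+\log qB\leq n$, we obtain
\begin{equation}\label{eqnInside}
\sum_{\gamma\in S+D}h(Y_\gamma)\leq\left(1+\frac1n\right)\abs{S}(1+\log qB)\leq\abs{S}(2+\log qB).
\end{equation}

Now let $\gamma\notin S+D$.
If $\sigma_\gamma=0$ then $h(Y_\gamma)=0$.
Otherwise put $y=1/(16\sigma_\gamma^2)$.
By \eqref{eqnStop} and \eqref{eqnnLarge} we have $y\geq\ell\geq1$.
Since $y\leq e^{y/2}$, it follows from \eqref{eqnEntSmall} that
\[
h(Y_\gamma)\leq4e^{-y}=64\sigma_\gamma^2\,ye^{-y}\leq64\sigma_\gamma^2e^{-\ell/2}=\mu(\gamma-S).
\]
Therefore
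\begin{equation}\label{eqnOutside}
\sum_{\gamma\notin S+D}h(Y_\gamma)\leq\sum_{\gamma\in\Z^s}\mu(\gamma-S)\leq\abs{S}.
\end{equation}

By \eqref{eqnInside} and \eqref{eqnOutside}, the entropy of the vector $(Y_\gamma)$ is at most $\abs{S}\log(e^3qB)$.
As $q>e^3B$, this is less than $2\abs{S}\log q$, the entropy of $(u,v)$.
Hence two distinct values of $(u,v)$ produce the same vector $(Y_\gamma)$.
Their difference is the required pair $(U,V)$.
\end{proof}

\section{Monomial substitutions}\label{secSubst}

For a vector $\gamma$, let $\abs{\gamma}$ denote the largest absolute value of its entries.
Given a homomorphism $A:\Z^t\to\Z^s$, define
\[
\rho(A)=\min\{\abs{\gamma}:\gamma\in\Z^t,\ \gamma\neq0,\ A\gamma=0\},
\]
with $\rho(A)=\infty$ if $A$ is injective.
When $s=1$ we regard $A$ as a row vector $(a_1,\ldots,a_t)$, so that $G_A(z)=G(z^{a_1},\ldots,z^{a_t})$.
We use the following four published theorems.
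In the first two, $s=1$.

\begin{enumerate}
\item[(a)] (Lawton \cite{Lawton}.)
If $G\in R_t$ is nonzero, then $M(G_A)\to M(G)$ as $\rho(A)\to\infty$.

\item[(b)] (Bombieri and Zannier; see \cite[Appendix]{Schinzel} and \cite[Theorem~1.6]{BMZ}.)
If $G$ and $H$ are coprime elements of $R_t$, there is a constant $C(G,H)$ such that, whenever $\rho(A)>C(G,H)$, every common zero of $G_A$ and $H_A$ in $\C^\times$ is a root of unity.

\item[(c)] (Laurent \cite{Laurent}.)
The torsion points on a closed subvariety of $(\C^\times)^t$ lie in finitely many cosets contained in that subvariety, each of which is the translate of a subtorus by a torsion point.

\item[(d)] (Evertse, Schlickewei, and Schmidt \cite{ESS}.)
Let $b_1,\ldots,b_m\in\C^\times$, and let $\Gamma$ be a subgroup of $(\C^\times)^m$ of finite rank.
The number of solutions in $\Gamma$ of $b_1y_1+\cdots+b_my_m=1$ for which no nonempty subsum of the left side vanishes is bounded in terms of $m$ and the rank of $\Gamma$.
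\end{enumerate}

We first extend (a) and (b) to arbitrary $s$.

\begin{lemma}\label{lemSubst}
Let $G$ and $H$ be nonzero elements of $R_t$, and let $\epsilon>0$.
There is a number $\rho_0$ such that the following hold for every $s$ and every $A:\Z^t\to\Z^s$ with $\rho(A)>\rho_0$.
\begin{enumerate}
\item[(i)] $G_A\neq0$ and $\abs{M(G_A)-M(G)}\leq\epsilon$.
\item[(ii)] If $G$ is nonreciprocal, then so is $G_A$.
\item[(iii)] If $G$ and $H$ are coprime, then every common divisor of $G_A$ and $H_A$ in $R_s$ has measure~$1$.
\end{enumerate}
In particular, $M(G_A)=M(G)$ when $A$ is injective.
\end{lemma}

\begin{proof}
Let $E$ be the set of exponents of $G$.
We take $\rho_0$ so large that $A$ is injective on $E+E$, hence on $E$, and also on the exponents of $H$.
Then $G_A$ and $H_A$ have the same nonzero coefficients as $G$ and $H$.

Write $G=\sum c_\gamma x^\gamma$.
If $G_A$ is reciprocal, there are a permutation $\tau$ of $E$ and a fixed sign such that $c_{\tau(\gamma)}=\pm c_\gamma$ and $A(\gamma+\tau(\gamma))$ is independent of $\gamma$.
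Then $\gamma+\tau(\gamma)$ is independent of $\gamma$, so $G$ is reciprocal.
This proves (ii).

Suppose that $s=1$.
After increasing $\rho_0$, we obtain (i) from (a).
If $G$ and $H$ are coprime, then a common divisor of $G_A$ and $H_A$ has content~$1$, and by (b) its zeros in $\C^\times$ are roots of unity.
It is therefore a unit times a product of cyclotomic polynomials, and (iii) follows.

For general $s$, let $K_m:\Z^s\to\Z$ be the row vector $(1,m,\ldots,m^{s-1})$, so that $\rho(K_m)\geq m$.
If $\rho(A)>\rho_0$, then $\rho(K_mA)>\rho_0$ for all large $m$.
By (a) applied to $G_A$, we have $M(G_{K_mA})\to M(G_A)$, so (i) follows from the case $s=1$.
Similarly, if $\Phi$ is a common divisor as in (iii), then $\Phi_{K_m}$ divides both $G_{K_mA}$ and $H_{K_mA}$.
Hence $M(\Phi)=\lim M(\Phi_{K_m})=1$.
\end{proof}

\begin{cor}\label{corSmyth}
Every $P\in\NN$ satisfies $M(P)\geq\theta_0$.
\end{cor}

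\begin{proof}
Apply \eqref{eqnSmyth} to $P_{K_m}$ for large $m$, and use parts (i) and (ii) of the lemma.
\end{proof}

We call $G\in R_t$ \textit{full} if $\dim G=t$.
Every irreducible polynomial $F$ of positive dimension is a unit times $G_J$, where $J$ is injective and $G$ is full and irreducible.
To see this, multiply $F$ by a unit so that $0$ is one of its exponents, and let $J$ be an isomorphism from $\Z^t$ onto the group generated by the exponents.
A factorization of $G$ into nonunits would give one of $F$.
Moreover, $M(G)=M(F)$, and $G$ is nonreciprocal if $F$ is.

The next lemma is needed only for Theorem~\ref{thmCount}.
It shows that removing the cyclotomic factors of $G_A$ leaves a positive proportion of the degree.

\begin{lemma}\label{lemDegree}
Let $G\in\NN\cap R_t$ be full.
There are positive numbers $\rho_G$ and $c_G$ such that, if $A:\Z^t\to\Z$ satisfies $\rho(A)>\rho_G$, and if $G_A=\Phi P$ in $R_1$ with $M(\Phi)=1$, then $\deg P\geq c_G\abs{A}$.
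\end{lemma}

\begin{proof}
When $\rho(A)$ is large, $\deg G_A$ is the maximum of $A(\gamma-\gamma')$ over all pairs of exponents of $G$.
Since $G$ is full, this maximum defines a norm on real row vectors $A$.
Hence $\deg G_A\geq2c_G\abs{A}$ for some $c_G>0$, and it suffices to show that $\deg\Phi\leq c_G\abs{A}$.

By Kronecker's theorem, each zero $\zeta\in\C^\times$ of $\Phi$ is a root of unity.
The polynomial $G$ vanishes at the torsion point $(\zeta^{a_1},\ldots,\zeta^{a_t})$, and by complex conjugation so does $G^*$.
Since $G$ and $G^*$ are coprime, their set of common zeros has codimension at least~$2$.
If $t=1$ it is empty, and we are done.
If $t\geq2$, then (c) provides finitely many pairs of linearly independent vectors $\gamma,\delta\in\Z^t$ such that each torsion point in this set satisfies $x^\gamma=x^\delta=1$ for one of the pairs.

Fix such a pair.
When $\rho(A)$ is large, the integers $A\gamma$ and $A\delta$ are nonzero.
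Let $m$ be their greatest common divisor.
The zeros $\zeta$ associated with this pair satisfy $\zeta^m=1$.
Now
\[
\frac{A\delta}{m}\,\gamma-\frac{A\gamma}{m}\,\delta
\]
is a nonzero integer vector in the kernel of $A$, so $m\leq2t\abs{\gamma}\abs{\delta}\abs{A}/\rho(A)$.
Thus $\Phi$ has $O_G(\abs{A}/\rho(A))$ distinct zeros in $\C^\times$.
By the nonvanishing of Vandermonde determinants, the multiplicity of each is less than the number of terms of $G_A$.
We conclude that $\deg\Phi\ll_G\abs{A}/\rho(A)$, and the lemma follows on choosing $\rho_G$ large enough.
\end{proof}

\section{Proofs of the theorems}\label{secProofs}

We begin with Theorem~\ref{thmShort}, on which the others depend.

\begin{proof}[Proof of Theorem~\ref{thmShort}]
Choose $W$ as in Lemma~\ref{lemSzego}, and let $U$ and $V$ be the polynomials given by Lemma~\ref{lemBox} for $f=PW$ and $g=QW$.
Then every coefficient of $(UP+VQ)W$ is less than~$1$ in absolute value.
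If $UP+VQ$ were nonzero, its term of least exponent would also be the term of least exponent in $(UP+VQ)W$.
This is impossible, because the coefficient of that term is a nonzero integer.
Hence $UP+VQ=0$.
Since $P$ and $Q$ are nonzero and $U$ and $V$ do not both vanish, neither of them vanishes.
\end{proof}

The following compactness statement links Theorem~\ref{thmShort} to the results of section~\ref{secSubst}.
Reducing the number of variables until no short linear relation remains is a standard device for sparse polynomials; it is used, for instance, in \cite{FGS} and \cite{SmythClosed}.

\begin{lemma}\label{lemCompact}
For $k\geq1$, let $P_k\in R_{s_k}$ be irreducible and of positive dimension, and let $Q_k\in R_{s_k}$ be a polynomial not divisible by $P_k$.
Suppose that $M(P_k,Q_k)$ is bounded.
Then there is a full irreducible polynomial $G\in R_t$ such that, along a subsequence,
\begin{equation}\label{eqnCompact}
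G_{A_k}=\Phi_kP_k,\qquad M(\Phi_k)=1,\qquad \rho(A_k)\to\infty
\end{equation}
for suitable $A_k:\Z^t\to\Z^{s_k}$ and $\Phi_k\in R_{s_k}$.
Along this subsequence $M(P_k)\to M(G)$.
If the $P_k$ lie in $\NN$, then so does $G$.
\end{lemma}

\begin{proof}
Theorem~\ref{thmShort} gives relations $U_kP_k+V_kQ_k=0$, in which $U_k$ and $V_k$ are nonzero and have boundedly many terms and bounded coefficients.
Note that $P_k$ divides $V_k$.
On a subsequence, the lists of nonzero coefficients of $U_k$ and $V_k$ do not depend on $k$.
Introducing one variable for each term, we may then write
\begin{equation}\label{eqnRep}
U_k=U_{A_k},\qquad V_k=V_{A_k},
\end{equation}
with fixed $U,V\in R_t$ and with homomorphisms $A_k:\Z^t\to\Z^{s_k}$.

Among all representations \eqref{eqnRep} that hold along some subsequence, select one with $t$ least.
We have $t\geq1$, since $V_k$ is not constant.
If $\rho(A_k)$ did not tend to infinity, then a fixed nonzero vector $\gamma$, which we may take to be primitive, would lie in the kernel of infinitely many $A_k$.
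These maps would factor through $\Z^t/\Z\gamma\cong\Z^{t-1}$, contrary to the choice of $t$.
So $\rho(A_k)\to\infty$.

After dividing $U$ and $V$ by their greatest common divisor, we have coprime $U$ and $V$ that still satisfy $U_{A_k}P_k+V_{A_k}Q_k=0$.
Because $P_k$ is prime and does not divide $Q_k$, there exists $\Psi_k\in R_{s_k}$ with
\[
V_{A_k}=\Psi_kP_k,\qquad U_{A_k}=-\Psi_kQ_k.
\]
By Lemma~\ref{lemSubst}(iii), we have $M(\Psi_k)=1$ for all large $k$.
Now $V$ has an irreducible factor $G$ such that $P_k$ divides $G_{A_k}$ for infinitely many $k$.
For these $k$ the quotient $\Phi_k=G_{A_k}/P_k$ divides $\Psi_k$, and we obtain \eqref{eqnCompact}.

The polynomial $G$ has positive dimension, so it is a unit times $G'_J$, with $J$ injective and $G'$ full and irreducible.
Since $\rho(A_kJ)\to\infty$, we may replace $G$ and $A_k$ by $G'$ and $A_kJ$, and so assume that $G$ is full.
By Lemma~\ref{lemSubst}(i), $M(P_k)=M(G_{A_k})\to M(G)$.

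Finally, suppose that $P_k\in\NN$.
If $G$ were reciprocal, then $G_{A_k}$ would be reciprocal too.
The prime $P_k^*$ would then divide $\Phi_kP_k$, and hence $\Phi_k$.
But $M(P_k^*)\geq\theta_0$ by Corollary~\ref{corSmyth}, while $M(\Phi_k)=1$.
So $G\in\NN$.
\end{proof}

Taking $Q_k=P_k^*$, we see that the lemma applies to every sequence in $\NN$ of bounded measure.

\begin{proof}[Proof of Theorem~\ref{thmClosed}]
Let $\beta$ be a limit point of $\MM_r$.
Choose $P_k\in\NN$ with $\dim P_k\geq r$, such that $M(P_k)\to\beta$ and $M(P_k)\neq\beta$.
Lemma~\ref{lemCompact} gives a full polynomial $G\in\NN\cap R_t$ that satisfies \eqref{eqnCompact}, and $M(G)=\beta$.
The maps $A_k$ are not injective, since otherwise $M(P_k)=M(G_{A_k})=M(G)$.
The Newton polytope of a product is the sum of the Newton polytopes of the factors, so
\[
\dim G=t>\rank A_k\geq\dim G_{A_k}\geq\dim P_k\geq r.
\]
Thus $\beta\in\MM_{r+1}$.
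As $\MM_{r+1}\subseteq\MM_r$, the set $\MM_r$ is closed.

For $r\geq2$, the upper bound in \eqref{eqnBeta} follows by applying \eqref{eqnLandau} to $1+x_1+\cdots+x_r$, which lies in $\NN$.
For $r=1$ we have $\beta_1=\theta_0<\sqrt2$.
For the lower bound, let $P\in\NN$ have $\dim P\geq r$.
Apply Theorem~\ref{thmShort} with $Q=P^*$ and $B=\lfloor\sqrt2\,M(P)\rfloor+1$.
Then $P$ divides $V$, so
\[
r\leq\dim P\leq\dim V<70000\,B^4\log B.
\]
Hence $B\gg(r/\log2r)^{1/4}$, and the result follows because $B\leq3M(P)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmFamilies}]
We prove slightly more.
Say that a full polynomial $G\in\NN$ \textit{covers} $P$ if $G_A=\Phi P$ for some $\Phi$ and $A$ with $M(\Phi)=1$ and $\rho(A)>\rho_G$, where $\rho_G$ is the number in Lemma~\ref{lemDegree}.
We may assume that $B\geq\theta_0$.
Let $G_1,G_2,\ldots$ be an enumeration of the full members of $\NN$ of measure at most $B$.
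We claim that finitely many of them suffice to cover every $P\in\NN$ with $M(P)\leq B$.

If not, then for each $k$ there exists $P_k\in\NN$, with $M(P_k)\leq B$, that is covered by none of $G_1,\ldots,G_k$.
Let $G$ be the polynomial that Lemma~\ref{lemCompact} attaches to this sequence.
It is a full member of $\NN$, and $M(G)\leq B$, so $G=G_j$ for some $j$.
By \eqref{eqnCompact}, it covers $P_k$ for infinitely many $k$, which is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmCount}]
Suppose first that $B<\beta_{r+1}$, and let $\GG$ be the finite set found in the preceding proof.
Each $G\in\GG$ is full and has measure less than $\beta_{r+1}$, so it has at most $r$ variables.
A polynomial $P$ counted by $N(B,d)$ is covered by some $G\in\GG$, and by Lemma~\ref{lemDegree} the corresponding vector $A$ satisfies $\abs{A}\leq d/c_G$.
The pair $(G,A)$ determines $P$ up to a unit, since $P$ is the only irreducible factor of $G_A$ with measure greater than~$1$.
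There are $O_B(d^r)$ such pairs.

Now suppose that $B>\beta_r$.
Choose a full $G\in\NN\cap R_t$ with $t\geq r$ and $M(G)=\beta_r$.
After multiplying by a unit, we may write
\[
G=c_0+c_1x^{\gamma_1}+\cdots+c_mx^{\gamma_m},
\]
where the $c_i$ are nonzero and the $\gamma_i$ are distinct nonzero vectors that span $\R^t$.
Let $H$ be a nonempty proper subsum of $G$.
The Newton polytope of $H$ lies in that of $G$, so if $G$ divided $H$ the quotient would be a constant.
This is impossible, and so $G$ and $H$ are coprime.

By Lemma~\ref{lemSubst}, there is therefore a number $\rho_0$ with the following property.
If $A:\Z^t\to\Z$ has $\rho(A)>\rho_0$, then $G_A$ is nonreciprocal, $M(G_A)\leq B$, and for each subsum $H$ as above the common divisors of $G_A$ and $H_A$ have measure~$1$.
The vectors with $\rho(A)\leq\rho_0$ lie on finitely many hyperplanes, and $\deg G_A\ll_G\abs{A}$.
So for large $d$ there are $\gg_B d^t$ vectors $A$ with $\rho(A)>\rho_0$ and $\deg G_A\leq d$.
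For each of them $G_A$ has a nonreciprocal irreducible factor, and this factor is counted by $N(B,d)$.

It remains to show that a given $P\in\NN\cap R_1$ divides $G_A$ for only boundedly many of these vectors.
Let $\alpha\in\C^\times$ be a zero of $P$; it is not a root of unity.
If $P$ divides $G_A$, then the numbers $y_i=\alpha^{A\gamma_i}$ satisfy
\[
-\frac{c_1}{c_0}\,y_1-\cdots-\frac{c_m}{c_0}\,y_m=1.
\]
No nonempty subsum of the left side vanishes, for otherwise $P$ would divide one of the polynomials $H_A$, although $M(P)>1$.
The point $(y_1,\ldots,y_m)$ lies in the group $(\alpha^{\Z})^m$, which has rank $m$.
By (d), the number of possibilities for this point is bounded in terms of $m$ alone.
The point determines the integers $A\gamma_i$, and hence it determines $A$.
\end{proof}

We remark that Lemma~\ref{lemCompact} also applies to some reciprocal polynomials.
Suppose that $P$ is irreducible and has degree $w\geq1$ in $x_1$, and let $Q$ be its leading coefficient with respect to that variable.
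Then $P$ does not divide $Q$.
If the other variables are fixed on the torus, and $m$ is the measure of the resulting polynomial in $x_1$, then $\abs{P}\leq2^wm$ for $\abs{x_1}=1$, and $\abs{Q}\leq m$.
Integrating gives
\[
M(P,Q)\leq(4^w+1)^{1/2}M(P).
\]
Thus, for irreducible polynomials whose degrees in $x_1$ are positive and bounded, every finite limit of their measures is again the measure of an irreducible integer polynomial.
No restriction is needed on the number of other variables or on the degrees in them.

Finally, the number of terms in Theorem~\ref{thmShort} must be allowed to grow at least exponentially with $B$.
For an even integer $s\geq2$, let
\[
P=\Bigl(1+\sum_{i=1}^s\frac{1+x_i}{1-x_i}\Bigr)\prod_{i=1}^s(1-x_i)
=\sum_{I\subseteq\{1,\ldots,s\}}(-1)^{\abs{I}}\bigl(s+1-2\abs{I}\bigr)\prod_{i\in I}x_i.
\]
This polynomial is nonreciprocal, has content~$1$, and has degree~$1$ in each variable.
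It is irreducible, since a factorization would separate two of the variables and so force $(s+1)(s-3)=(s-1)^2$.
The first factor above has positive real part in the open unit polydisc, so $P$ has no zeros there.
Applying Jensen's formula to $z\mapsto P(zx)$ and integrating over $x\in\T^s$, we find that $M(P)=\abs{P(0)}=s+1$.
On the other hand, the Newton polytope of $P$ is a cube, and a sum of polytopes has at least as many vertices as each summand.
Every nonzero multiple of $P$ therefore has at least $2^{M(P)-1}$ terms.

\begin{thebibliography}{99}

\bibitem{BMZ}
E.~Bombieri, D.~Masser, and U.~Zannier, \textit{Anomalous subvarieties---structure theorems and applications}, Int. Math. Res. Not. IMRN (2007), Art. ID rnm057.

\bibitem{BV}
E.~Bombieri and J.~D. Vaaler, \textit{Polynomials with low height and prescribed vanishing}, Analytic Number Theory and Diophantine Problems, Progr. Math., vol.~70, Birkh\"auser, Boston, 1987, pp.~53--73.

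\bibitem{BMV}
P.~Borwein, M.~J. Mossinghoff, and J.~D. Vaaler, \textit{Generalizations of Gon\c{c}alves' inequality}, Proc. Amer. Math. Soc. \textbf{135} (2007), 253--261.

\bibitem{Boyd}
D.~W. Boyd, \textit{Speculations concerning the range of Mahler's measure}, Canad. Math. Bull. \textbf{24} (1981), 453--469.

\bibitem{Cantor}
D.~G. Cantor, \textit{Power series with integral coefficients}, Bull. Amer. Math. Soc. \textbf{69} (1963), 362--366.

\bibitem{DD}
J.~D. Dixon and A.~Dubickas, \textit{The values of Mahler measures}, Mathematika \textbf{51} (2004), 131--148.

\bibitem{DS}
E.~Dobrowolski and C.~J. Smyth, \textit{Mahler measures of polynomials that are sums of a bounded number of monomials}, Int. J. Number Theory \textbf{13} (2017), 1603--1610.

\bibitem{DK}
A.~Dubickas and S.~V. Konyagin, \textit{On the number of polynomials of bounded measure}, Acta Arith. \textbf{86} (1998), 325--342.

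\bibitem{ESS}
J.-H. Evertse, H.~P. Schlickewei, and W.~M. Schmidt, \textit{Linear equations in variables which lie in a multiplicative group}, Ann. of Math. (2) \textbf{155} (2002), 807--836.

\bibitem{FGS}
M.~Filaseta, A.~Granville, and A.~Schinzel, \textit{Irreducibility and greatest common divisor algorithms for sparse polynomials}, Number Theory and Polynomials, London Math. Soc. Lecture Note Ser., vol.~352, Cambridge Univ. Press, 2008, pp.~155--176.

\bibitem{Goncalves}
J.~V. Gon\c{c}alves, \textit{L'in\'egalit\'e de W.~Specht}, Univ. Lisboa Revista Fac. Ci. A (2) \textbf{1} (1950), 167--171.

\bibitem{GS}
B.~Green and T.~Sanders, \textit{A quantitative version of the idempotent theorem in harmonic analysis}, Ann. of Math. (2) \textbf{168} (2008), 1025--1054.

\bibitem{HL}
H.~Helson and D.~Lowdenslager, \textit{Prediction theory and Fourier series in several variables}, Acta Math. \textbf{99} (1958), 165--202.

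\bibitem{Hoeffding}
W.~Hoeffding, \textit{Probability inequalities for sums of bounded random variables}, J. Amer. Statist. Assoc. \textbf{58} (1963), 13--30.

\bibitem{Laurent}
M.~Laurent, \textit{\'Equations diophantiennes exponentielles}, Invent. Math. \textbf{78} (1984), 299--327.

\bibitem{Lawton}
W.~M. Lawton, \textit{A problem of Boyd concerning geometric means of polynomials}, J. Number Theory \textbf{16} (1983), 356--362.

\bibitem{Lehmer}
D.~H. Lehmer, \textit{Factorization of certain cyclotomic functions}, Ann. of Math. (2) \textbf{34} (1933), 461--479.

\bibitem{Mignotte}
M.~Mignotte, \textit{Sur les multiples des polyn\^omes irr\'eductibles}, Bull. Soc. Math. Belg. \textbf{27} (1975), 225--229.

\bibitem{PZ}
V.~Yu. Protasov and T.~Zaitseva, \textit{Self-affine 2-attractors and tiles}, arXiv:2007.11279.

\bibitem{Salem}
R.~Salem, \textit{A remarkable class of algebraic integers. Proof of a conjecture of Vijayaraghavan}, Duke Math. J. \textbf{11} (1944), 103--108.

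\bibitem{Schinzel}
A.~Schinzel, \textit{Polynomials with Special Regard to Reducibility}, with an appendix by U.~Zannier, Encyclopedia Math. Appl., vol.~77, Cambridge Univ. Press, 2000.

\bibitem{Smyth71}
C.~J. Smyth, \textit{On the product of the conjugates outside the unit circle of an algebraic integer}, Bull. London Math. Soc. \textbf{3} (1971), 169--175.

\bibitem{SmythSurvey}
C.~J. Smyth, \textit{The Mahler measure of algebraic numbers: a survey}, Number Theory and Polynomials, London Math. Soc. Lecture Note Ser., vol.~352, Cambridge Univ. Press, 2008, pp.~322--349.

\bibitem{SmythClosed}
C.~J. Smyth, \textit{Closed sets of Mahler measures}, Proc. Amer. Math. Soc. \textbf{146} (2018), 2359--2372.

\end{thebibliography}

\end{document}
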